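\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\cT}{\mathcal T}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\cM}{\mathcal M}
\newcommand{\fc}{\mathfrak c}
\newcommand{\fa}{\mathfrak a}
\newcommand{\sS}{\mathsf S}
\newcommand{\sA}{\mathsf A}
\newcommand{\sg}{\mathsf g}
\newcommand{\sss}{\mathsf s}
\newcommand{\sm}{\mathsf m}
\newcommand{\su}{\mathsf u}
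\newcommand{\sr}{\mathsf r}
\newcommand{\bpsi}{\boldsymbol\psi}
\newcommand{\vo}{v_{\phi}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\dv}{\operatorname{div}}

\title{Formation of Naked Singularities in the Einstein--Boltzmann System}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the gravitational collapse of a gas of massive hard balls, governed by the Einstein--Boltzmann system. Naked singularities arising from smooth data are known for fluids, and kinetic matter is usually expected to be better behaved. We show that the Einstein--Boltzmann system has smooth, asymptotically flat, spherically symmetric data of arbitrarily small mass whose development contains a naked singularity. The curvature blows up at the centre in finite proper time, no symmetry sphere is trapped, and future null infinity is incomplete.

The singularity is modelled on a self-similar implosion of a radiation fluid in flat space. In self-similar variables the mean free path, the rest mass and the gravitational field all decay exponentially. We control them by a weighted energy estimate that is uniform up to the Cauchy horizon, select finitely many unstable modes, and join the solution to a Schwarzschild exterior across a thin null strip.
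\end{abstract}

\tableofcontents

\section{Introduction}

This paper concerns the Einstein--Boltzmann system for particles of unit rest mass,
\begin{equation}\label{EB}
R_{ab}-\tfrac12Rg_{ab}=8\pi\int f\,p_ap_b\,\frac{dp}{p^0},\qquad \mathbb X f=p^0Q(f,f).
\end{equation}
Here $g$ is the spacetime metric, $f\ge0$ is the distribution function, and $\mathbb X$ is the geodesic spray. Momenta are written in an orthonormal frame, with $p^0=\sqrt{1+|p|^2}$ and $\hat p=p/p^0$. The collision operator is that of \emph{hard balls}, with a constant cross section $\sigma>0$:
\begin{equation}\label{Q}
Q(f_1,f_2)(p)=\sigma\int_{\R^3}\int_{\mathbb S^2}\vo\,\big(f_1(p')f_2(q')-f_1(p)f_2(q)\big)\,d\omega\,dq,\qquad \vo=\frac{\sg\sqrt{\sss}}{2p^0q^0}.
\end{equation}
In this formula $\sss=(p^0+q^0)^2-|p+q|^2$ and $\sg=\sqrt{\sss-4}$. The momenta $p',q'$ equal $\pm\sg\omega/2$ in the centre-of-momentum frame; see \cite{Strain}.

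The weak cosmic censorship conjecture of Penrose \cite{Penrose} says that singularities formed in collapse are hidden from distant observers. Christodoulou \cite{Chr99} formulated it as the completeness of future null infinity for generic asymptotically flat data. Exceptions are known for several models. Christodoulou found them for dust \cite{Chr84} and for a scalar field \cite{Chr94}, and Rodnianski--Shlapentokh-Rothman \cite{RSR} found them in vacuum. The last two examples have limited regularity. Guo--Had\v zi\'c--Jang \cite{GHJ}, following the numerical work of Ori--Piran \cite{OP}, obtained naked singularities from smooth data for the Einstein--Euler system with small sound speed.

Fluids break down even without gravity. This is one reason why kinetic matter has been proposed as a fairer test of the conjecture; see the survey \cite{And}. For collisionless matter in spherical symmetry, small data disperse \cite{RR} and a first singularity can only occur at the centre \cite{RRS,DR}. The self-similar singularities of Rendall--Vel\'azquez \cite{RV} have a distribution function that is a singular measure. For \eqref{EB}, local existence under conditions on the cross section goes back to \cite{BCB}; see also \cite{LR}. In flat space, Andr\'easson--Calogero--Illner \cite{ACI} proved blowup after deleting the loss term. We know of no earlier example of a naked singularity that forms from smooth data in a kinetic matter model.

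Our construction comes from the theory of implosion. Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS} built smooth imploding Euler profiles and showed that viscosity can be treated as a decaying perturbation of them. The method was developed in \cite{BCG,CGSS}. Gu--Huang \cite{GH}, whose scheme we follow, applied it to the Navier--Stokes--Korteweg system. Bedrossian et al.\ \cite{BCGJVY} lifted an implosion to the Newtonian Landau equation. Jiang--Shao--Wei--Zhang--Zhou \cite{JSWZZ} and Chen--Gualdani--Ji--Sun--Yang \cite{CGJSY} did the same for the Newtonian Boltzmann equation. These three kinetic results concern kernels $|v-v_*|^\gamma$ with $\gamma>\sqrt3$, and Golding--Henderson--Silvestre \cite{GHS} showed that the known isentropic profiles cannot reach Newtonian hard spheres. Smooth relativistic implosions were first constructed by Shao--Wei--Zhang \cite{SWZ}.

It is natural to ask whether a gas with an ordinary cross section can form a singularity that is visible from infinity. We show that it can.

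\subsection{Equations in Schwarzschild Coordinates}

Let $x\in\R^3$, $r=|x|$, $e=x/r$, and
\[
g=-e^{2\mu}dt^2+e^{2\lambda}dr^2+r^2d\Omega^2,\qquad f(t,Ox,Op)=f(t,x,p)\quad(O\in O(3)).
\]
Put $\fc=e^{\mu-\lambda}$, $Z_i=p^0\p_{p_i}$, and
\[
\rho=\int p^0f\,dp,\qquad \mathbf j=\int pf\,dp,\qquad j=e\cdot\mathbf j,\qquad \mathsf P=\int p\otimes\hat p\,f\,dp .
\]
In the frame of \cite{RR}, system \eqref{EB} reduces to
\begin{gather}
\cT f:=\p_tf+\fc\,\hat p\cdot\nabla_xf-\cF\cdot Zf=e^\mu Q(f,f),\qquad
\cF=e^{\mu+\lambda}\Big(\frac{m}{r^3}x+4\pi\mathsf Px-4\pi(\hat p\cdot\mathbf j)x\Big),\label{kin}\\
e^{-2\lambda}=1-\frac{2m}r,\qquad \p_rm=4\pi r^2\rho,\qquad \nabla\mu=e^{2\lambda}\Big(\frac m{r^3}x+4\pi\mathsf Px\Big).\label{field}
\end{gather}
We work on regions $r_-(t)\le r\le r_+(t)$, where either $r_-=0$ or $r_-=t+s>0$. At the inner boundary we impose
\begin{equation}\label{bc}
m=\mu=0\quad\text{if }r_-=0;\qquad\qquad \mu=\lambda,\quad \frac{d}{dt}m(t,r_-)=4\pi r_-^2(\rho-j)\quad\text{if }r_-=t+s .
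\end{equation}
In the first case $t$ is proper time at the centre. In the second case the inner boundary is an outgoing null cone. Solutions of \eqref{kin}--\eqref{bc} solve \eqref{EB}, by Lemma \ref{local}.

\subsection{Self-similar Analysis}

For $U=(\varsigma,\theta,\bpsi)\in\R^5$, let $\su$ be the four-velocity with rapidity vector $\bpsi$, and define the equilibrium
\[
M[U](p)=\exp\Big(\varsigma-e^{\varsigma/4-\theta}\,(\su^0p^0-\vec\su\cdot p)\Big).
\]
Write $\cT_0=\p_t+\hat p\cdot\nabla_x$. For zero rest mass the pressure of $M[U]$ is $8\pi e^{4\theta}$. In that case the conservation laws $\int(1,p^0,p)\cT_0M[U]\,dp=0$ are the Euler equations of a radiation fluid in Minkowski space:
\begin{equation}\label{euler}
\su^a\p_a\varsigma=0,\qquad \su^a\p_a\theta+\tfrac13\p_a\su^a=0,\qquad \su^a\p_a\su^b+\p^b\theta+\su^b\su^a\p_a\theta=0 .
\end{equation}
Proposition \ref{profile} provides an exponent $\beta\in(0.337,0.347)$ and a smooth radial solution $\bar U=(0,\bar\theta,\bar\psi e)$ of \eqref{euler} on
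\[
\mathcal C=\{t\le|x|\}\setminus\{(0,0)\}.
\]
Its velocity is homogeneous of degree $0$ and its temperature $e^{\bar\theta}$ is homogeneous of degree $-\beta$. Let $\ell\sim|t|+r$ be the scale function of Lemma \ref{scale}. At scale $\ell$, the Knudsen number, the ratio of rest mass to temperature, and $m/r$ have the sizes
\begin{equation}\label{small}
\eps:=\ell^{\delta}\quad(\delta:=3\beta-1>0),\qquad \ell^\beta\le\eps,\qquad \ell^{2-4\beta}\le\eps\qquad(\ell\le1).
\end{equation}
All three decay exponentially in the self-similar time $-\ln\ell$.

\subsection{Nonlinear perturbation equations}

Let $M=M[\bar U]$, with rest mass one, and let $\Phi=\p_U\ln M$. The five components of $\Phi$ form a basis of $\operatorname{span}(1,p^0,p)$. We split
\[
f=M+\tilde f,\qquad \tilde f=M\Phi\cdot W+G,\qquad \int(1,p^0,p)\,G\,dp=0 .
\]
With $LG=Q(M,G)+Q(G,M)$, equation \eqref{kin} becomes
\begin{equation}\label{pert}
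\cT\tilde f=e^\mu\big(LG+Q(\tilde f,\tilde f)\big)-\cT M .
\end{equation}
We define $\sS$ and the linearized Euler operator $\cP=\p_t+\sA^i\p_i+\mathsf B$ by
\begin{equation}\label{defP}
\sS=\ell^{3\beta}\int M\,\Phi\otimes\Phi\,dp,\qquad \sS\cP W=\ell^{3\beta}\int\Phi\,\cT_0(M\Phi\cdot W)\,dp ,
\end{equation}
where the integrals are computed with zero rest mass. The matrices $\sS>0$ and $\sS\sA^i$ are symmetric and homogeneous of degree $0$, and $\mathsf B$ is homogeneous of degree $-1$.

Our main result is the following.

\begin{theorem}\label{main}
Let $\sigma>0$ and $\eps_0>0$. There is a smooth, spherically symmetric solution $(\cM,g,f)$ of \eqref{EB}--\eqref{Q}, with $f\ge0$, whose past boundary is a spacelike Cauchy hypersurface $\Sigma\cong\R^3$, and which has the following properties.
\begin{enumerate}
\item[(i)] On $\Sigma$, the function $f$ and its derivatives decay faster than any power of $|p|$. Outside a compact subset of $\Sigma$, $f=0$ and the data are those of a static Schwarzschild slice of mass less than $\eps_0$.
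\item[(ii)] We have $2m/r\le\eps_0$ throughout $\cM$. In particular, if $\eps_0<1$, no symmetry sphere is trapped.
\item[(iii)] The centre is a timelike geodesic with proper time $t\in[-s_0,0)$, for some $s_0>0$. Along it,
\[
\rho=(24\pi+o(1))\,|t|^{-4\beta},\qquad R_{ab}R^{ab}\to\infty\qquad\text{as }t\to0^- .
\]
\item[(iv)] Every outgoing radial null geodesic from the centre is future complete, and $r\to\infty$ along it. Its redshift is bounded uniformly up to the singular time.
\end{enumerate}
\end{theorem}

\begin{remark}
The singularity is asymptotically self-similar. Near it, every fixed low moment of $f$ differs from that of $M[\bar U]$ by a fraction $O(\ell^{2\delta/5})$ of its natural size; see Lemma \ref{metric}.
\end{remark}

\begin{remark}
The data are obtained by tuning finitely many parameters, and we do not claim that they are stable. The theorem therefore says nothing against cosmic censorship for \emph{generic} data. The proof uses $\sigma>0$ in an essential way and does not apply to the Einstein--Vlasov system.
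\end{remark}

The singularity is naked in the sense of \cite{Chr99,RSR}.

\begin{corollary}[Incomplete future null infinity]\label{cor}
There is an outgoing null cone $\mathcal H$ in the Schwarzschild part of $\cM$, with affine generator $\mathsf L$ normalized by $\mathsf Lr=1$, which has the following property. The ingoing radial null geodesics that start on $\mathcal H$ with tangent $\underline{\mathsf L}$, $g(\mathsf L,\underline{\mathsf L})=-1$, have uniformly bounded affine length. None of them can be prolonged in a $C^2$ extension of $\cM$ for which $\Sigma$ is a Cauchy hypersurface.
\end{corollary}

\section{Notation and Sketch of the Proof}

\subsection{Notation and analytic conventions}

\paragraph{Derivatives.} The multi-indices $I,J$ are ordered lists. We write $\p_I$ for products of $x$-derivatives and $Z^J$ for products of the $Z_i$. Both $Z_i\hat p$ and the coefficients of $[Z_i,Z_j]=\hat p_iZ_j-\hat p_jZ_i$ are polynomials in $\hat p$.

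\paragraph{Pointwise norms.} With $\ang p=(1+|p|^2)^{1/2}$ and a large integer $n$, put
\begin{gather*}
N=M+\eps^2\ang{\ell^\beta p}^{-n},\qquad |G|_N^2=\ell^{3\beta}\int\frac{G^2}{N}\,dp,\\
|W|_l^2=\sum_{|I|\le l}\ell^{2|I|}|\p_IW|^2,\qquad |G|_l^2=\sum_{|I|+|J|\le l}\ell^{2|I|}|\p_IZ^JG|_N^2 .
\end{gather*}
The first formula in the second line is used for all functions of $(t,x)$, and the second for all functions of $(t,x,p)$. Since $M$ decays exponentially in $\ell^\beta|p|$,
\begin{equation}\label{logs}
\ang{\ell^\beta p}\frac MN\lesssim|\ln\eps|,\qquad |Z\ln N|\lesssim|\ln\eps|,\qquad \ell^i|\nabla^iN|\lesssim|\ln\eps|^iN\quad(i\le2).
\end{equation}
The substitution $p\mapsto\ell^\beta p$ changes the rest mass to $\ell^\beta$, multiplies $Q$ by $\ell^{-3\beta}=(\ell\eps)^{-1}$, and places the parameters of $M$ in a fixed compact set $\mathcal K$. The lemmas of Section \ref{sec:coll} therefore apply at every point, with $\eta=\eps^2$.

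\paragraph{Cells.} We partition each time slice into \emph{cells}. These are the ball $\{r\le|t|\}$, if $t<0$, and annuli whose radii have ratio between $2$ and $4$. On a cell $D$ the values of $\ell$ are comparable, as are those of $\eps$. We write
\[
\|h\|_l^2=\int_D|h|_l^2\,\ell^{-3}dx .
\]
The Sobolev inequality and \eqref{logs} give $\sup_D|h|_l\lesssim|\ln\eps|^2\|h\|_{l+2}$. There is no logarithm if $h$ is independent of $p$.

\paragraph{Constants.} The constants in $\lesssim$, $C$ and $c$ do not depend on the parameters $T,s,\zeta$ introduced below. A constant written $C_0$ is also independent of the order $k$ of the energy.

\subsection{Sketch of the Proof}

As in \cite{GH,MRRS}, we combine a damped top-order energy estimate with a spectral splitting at lower order. The decomposition $\tilde f=M\Phi\cdot W+G$ is of the usual macro--micro type \cite{LYY}. Two devices are adapted from \cite{JSWZZ}. The first is a weight with an equilibrium core and a polynomial tail; compare also \cite{GMM}. The second is to estimate $M\Phi\cdot\p_IW+\p_IG$ as a single quantity, which avoids a loss of derivatives. There are three further difficulties.
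\begin{itemize}
\item We need a profile with $\beta>1/3$ that stays regular up to the \emph{future} light cone of the singularity. The profiles of \cite{SWZ} have an eigenvalue ratio in $(3,4)$ at the sonic point, which here means $\beta<1/4$. We construct a suitable one by the shooting method of \cite{MRRS,BCG,SWZ}, and obtain the necessary signs from the absolute monotonicity of a separatrix.
\item Fast particles from the hot core travel along the Cauchy horizon, so all scales interact there. We use one energy for all scales, with a weight adapted to the sound cones. Gravity also forces us to differentiate in $p$. We use the boosts $Z_i$, which commute with $p^0Q$.
\item Far from the centre the gas is not hydrodynamic. We place $\Sigma$ close to the Cauchy horizon and cut off the matter in a thin shell. Massive particles fall behind light, and this gives global existence in the remaining null strip.
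\end{itemize}
Section 3 contains the estimates and Section 4 assembles the spacetime. Section 5 treats the collision operator, the profile, the linearized Euler operator and the local theory. It does not depend on Sections 3 and 4.

\section{Nonlinear Stability Analysis via Energy Methods}

\subsection{Parameter Hierarchy}

For a unit vector $\nu$, the eigenvalues of $\sA^i\nu_i$ are averages of $\hat p\cdot\nu$ against densities. By compactness their moduli are at most some $c_*<1$. We fix the parameters in the following order.
\begin{enumerate}
\item $R=2+12/(1-c_*)$ and $\gamma=9\delta/10$.
\item $n=6+2j_*$, where $j_*$ is so large that Lemma \ref{coerc} holds and $j_*\ge b+20$. Here $b$ is the absolute constant in the proof of Proposition \ref{strip}.
\item $k\ge8$ is large. Then $\varpi\in(4\delta/5,9\delta/10)$ and the projection $\Pi$ are given by Lemma \ref{spec}.
\item $T>0$ is small, then $h>0$ is small, and finally $0<s<h<T$.
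\end{enumerate}

\subsection{Domain and Choice of Initial Data}

We solve \eqref{kin}--\eqref{bc} for $-T\le t\le T$ on
\[
\Omega_t=\{r_-(t)\le r\le RT-2(t+T)\},\qquad r_-=0\ \ (t<0),\qquad r_-=t+s\ \ (t\ge0).
\]
At $t=0$ we restart from the limit of $f$ on $r\ge s$ and from the limit of $m(t,s)$. The solution for $t<0$ does not depend on $s$.

The \emph{core} $\{r\le R|t|,\ -T\le t<0\}$ lies in this domain. There we use $\tau=-\ln|t|$, $\tau_0=-\ln T$ and $y=x/|t|\in B_R$, and we write $|t|\cP=\p_\tau-\cL$. Let $X$ be the space of radial $W\in H^{k-1}(B_R)$. By density there is a finite-dimensional space $X_0$ of smooth radial functions on $\overline B_R$ such that $\Pi:X_0\to\Pi X$ is bijective. We take
\begin{equation}\label{data}
f(-T,x,p)=M\big[\bar U(-T,x)+\zeta(x/T)\big](p),\qquad \zeta\in X_0,\quad \|\zeta\|_X\le T^{4\delta/5}.
\end{equation}
Taylor's formula gives, on each initial cell,
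\begin{equation}\label{data2}
\|W-\zeta\|_k+\|G\|_k\lesssim\|\zeta\|_X^2 .
\end{equation}

\subsection{The Bootstrap Argument}

Define
\[
E=\int_{\Omega_t}\big(|W|_k^2+|G|_k^2\big)\ell^{-3-\gamma}dx,\qquad 
\cW^2=\int_{\Omega_t}|W|_{k-1}^2\,\ell^{-3-3\delta/2}dx,\qquad [h]=\int_{\Omega_t}h\,\ell^{-4-\gamma}dx .
\]

\begin{proposition}\label{boot}
Suppose that the solution with data \eqref{data} exists on $[-T,t_*]$ and satisfies
\begin{equation}\label{BA}
E\le1,\qquad \cW\le3 .
\end{equation}
Then
\begin{equation}\label{imp1}
\sup_{t\le t_*}E+\int_{-T}^{t_*}\big[\eps^{-1}|G|_k^2\big]\,dt\lesssim T^{\delta/10}.
\end{equation}
If moreover $\|W(\tau)\|_X\lesssim e^{-4\delta\tau/5}$ in the core for $t\le t_*$, then
\begin{equation}\label{imp2}
\cW\lesssim T^{\delta/20}.
\end{equation}
\end{proposition}

We assume \eqref{BA} in the next two subsections. On every cell it gives
\begin{equation}\label{cell}
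\|W\|_k+\|G\|_k\lesssim\eps^{9/20},\qquad \|W\|_{k-1}\lesssim\eps^{3/4}.
\end{equation}

\subsection{Lower-Order estimates}

We regard $\cF$ as an affine function of $\hat p$, and its norms are those of its coefficients.

\begin{lemma}\label{metric}
On every cell, $\sup|\tilde f|_{k-2}\lesssim\eps^{2/5}$ and
\[
\|\lambda\|_k+\|\mu\|_k+\|\ell\cF\|_k\lesssim\ell^{2-4\beta}\lesssim\eps .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{cell} and the Sobolev inequality. The moments $\rho,\mathbf j,\mathsf P$ are therefore $O(\ell^{-4\beta})$, both pointwise and in $\|\cdot\|_k$. We integrate \eqref{field} outwards from $r_-$ and use \eqref{bc}. Since $4\beta<2$, this gives $|m|\lesssim r^3\ell^{-4\beta}$ and $|\lambda|+|\mu|\lesssim\ell^{2-4\beta}$.

On an annular cell, the derivatives of $m$ and $\mu$ are read off from \eqref{field}. On the central cell we use
\begin{equation}\label{hardy}
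\frac{m}{r^3}=4\pi\int_0^1\rho(t,ax)\,a^2\,da ,
\end{equation}
so that $\|m/r^3\|_k\lesssim\|\rho\|_k$ by Minkowski's inequality. The product and composition rules in $H^k$ finish the proof.
\end{proof}

Write $\cT=\cT_0+\mathcal G$, where $\mathcal G=(\fc-1)\hat p\cdot\nabla-\cF\cdot Z$. By Lemma \ref{metric}, the coefficients of $\ell\mathcal G$, written in terms of $\ell\nabla$ and $Z$, are $O(\eps)$ in $\|\cdot\|_k$.

Let $\sS_1,\cP_1$ be given by \eqref{defP} with rest mass one. In the rescaled momentum, a rest mass $\sm=\ell^\beta$ changes $p^0$ by at most $\sm$ and $\hat p$ by at most $\sm/|p|$. Hence $\sS_1,\cP_1$ differ from $\sS,\cP$ by $O(\eps)$ in all scaled derivatives of their coefficients. For the same reason, and by \eqref{euler}, $\ell^{1+3\beta}\int\Phi\,\cT_0M\,dp=O(\eps)$ with all scaled derivatives.

The moments of \eqref{pert} are
\[
\sS_1\cP_1W=-\ell^{3\beta}\int\Phi\,\big(\hat p\cdot\nabla G+\cT_0M+\mathcal Gf\big)\,dp .
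\]
Setting $\cS=\cP W$, we conclude that on every cell
\begin{equation}\label{source}
\|\ell\cS\|_{k-1}+\|\ell\cP_1W\|_{k-1}\lesssim\|G\|_k+\eps,\qquad \|\ell\p_tW\|_{k-1}\lesssim1 .
\end{equation}

\subsection{Higher-Order estimates}

\begin{proof}[Proof of \eqref{imp1}]
For $|I|+|J|=l\le k$, put
\[
F_{IJ}=M\Phi\cdot\p_IW+\p_IG\quad(J=\emptyset),\qquad F_{IJ}=\p_IZ^JG\quad(J\neq\emptyset),
\]
and let $E_l=\sum_{|I|+|J|=l}\int\ell^{2|I|-3-\gamma}|F_{IJ}|_N^2dx$. The function $\p_IG$ has zero moments. By \eqref{orth}, it is almost orthogonal to $M\Phi$, so $\sum_lE_l\sim E$. Below, $O(\cdot)$ refers to the cell norm $\|\cdot\|_0$.

\smallskip\noindent\textbf{1. The equation for $F_{IJ}$.}
We claim that
\begin{equation}\label{eqF}
\ell^{|I|+1}\cT F_{IJ}=e^\mu\ell^{|I|+1}L\,\p_IZ^JG+O\big(1+\eps^{-1}\|G\|_{l-1}+\eps^{-3/5}\|G\|_k\big),
\end{equation}
where $\|G\|_{-1}=0$.

Consider first the collision terms. By \eqref{bil} and \eqref{Zrule}, the commutator of $\p_IZ^J$ with $L$ contributes $\eps^{-1}\|G\|_{l-1}$. Derivatives that fall on $e^\mu$ contribute $O(|\ln\eps|^2\|G\|_k)=O(1)$. In each term of $\p_IZ^JQ(\tilde f,\tilde f)$, one factor carries at most $k/2$ derivatives. By \eqref{cell}, these terms contribute at most
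\[
\eps^{-1}|\ln\eps|^2\|\tilde f\|_k\|\tilde f\|_{k-1}\lesssim\eps^{-1}|\ln\eps|^2\eps^{9/20}\big(\eps^{3/4}+\|G\|_k\big)\lesssim1+\eps^{-3/5}\|G\|_k .
\]

Let $J\ne\emptyset$. We differentiate \eqref{pert}, written as an equation for $G$. The remaining terms are $[\cT,\p_IZ^J]G$, $\p_IZ^J\cT M$ and $\p_IZ^J\cT(M\Phi\cdot W)$. Since $|I|\le k-1$, they are $O(1)$ by \eqref{source}.

Let $J=\emptyset$. We write $F_{I\emptyset}=\p_I\tilde f-d_I$, where $d_I=[\p_I,M\Phi]\cdot W$ contains at most $l-1$ derivatives of $W$. Then
\begin{equation}\label{exact}
\cT F_{I\emptyset}=\p_I\big(e^\mu Q(f,f)\big)-\p_I\cT_0M-\cT_0d_I-\big(\p_I\mathcal GM+[\p_I,\mathcal G]\tilde f+\mathcal Gd_I\big).
\end{equation}
After multiplication by $\ell^{l+1}$, the second and third terms are $O(1)$ and the last bracket is $O(\eps)$. This proves \eqref{eqF}.

\smallskip\noindent\textbf{2. The moments of the equation.}
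The first term of \eqref{exact} has zero moments, and the scaled moments of the second are $O(\eps)$. Also
\[
\cT_0d_I=\p_I\cT_0(M\Phi\cdot W)-\cT_0(M\Phi\cdot\p_IW).
\]
The vector $\Phi$ is an invertible matrix depending on $(t,x)$ applied to $(1,p^0,p)$. Hence $\ell^{3\beta}\int\Phi\,\cT_0d_I\,dp$ equals $\sS_1[\p_I,\cP_1]W$, plus terms containing at most $l-1$ derivatives of $\cP_1W$. By \eqref{source},
\[
\ell^{l+1+3\beta}\int\Phi\,\cT F_{I\emptyset}\,dp=-\ell^{l+1}\sS[\p_I,\cP]W+O(\|G\|_k+\eps).
\]
By \eqref{eqF}, we have $\eps\,\ell^{l+1}\cT F_{I\emptyset}=O(\|G\|_k+\eps)$. Thus \eqref{orth} gives
\begin{equation}\label{mom}
\ell^{l+1}\ang{\cT F_{I\emptyset},M\Phi}_N=-\ell^{l+1}\sS[\p_I,\cP]W+O(\|G\|_k+\eps).
\end{equation}

\smallskip\noindent\textbf{3. The energy identity.}
Let $\mathsf w=\ell^{2|I|-3-\gamma+3\beta}/N$. No particle enters $\Omega_t$ through its boundary, so
\[
\frac d{dt}\iint\mathsf wF_{IJ}^2\le\iint\mathsf w\Big(2F_{IJ}\cT F_{IJ}+F_{IJ}^2\big(\cT\ln\mathsf w+\dv\cT\big)\Big).
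\]
Here $\dv\cT$ is the divergence of $\cT$ in $(x,p)$. By Lemma \ref{metric} and \eqref{logs},
\[
\big|\ell(\cT\ln\mathsf w+\dv\cT)-2|I|\,\cT_0\ell\big|\le C_0\Big(1+\ang{\ell^\beta p}\frac MN\Big)+C\eps|\ln\eps| .
\]
We insert the definition of $F_{IJ}$ and treat its two parts separately.

The weight terms that contain $G$ are bounded on a cell by $C(\|G\|_k+|\ln\eps|\,\|G\|_k^2)$. In the weight terms quadratic in $V=\p_IW$, we use $0\le M-M^2/N\le\eps^2\ang{\ell^\beta p}^{-n}$. Up to an error $O(\eps)$, these terms are at most
\[
\ell^{2l}\Big(2l\,\ang{\sS(\p_t\ell+\sA^i\p_i\ell)V,V}+C_0|V|^2\Big).
\]

To pair $\cT F_{I\emptyset}$ with $M\Phi\cdot\p_IW$ we use \eqref{mom}. To pair $\cT F_{IJ}$ with $\p_IZ^JG$ we use \eqref{eqF} and Lemma \ref{coerc}. The moments of $\p_IZ^JG$ vanish if $J=\emptyset$. Otherwise, integration by parts in $p$ bounds them by $C|\p_IG|_N$, which has lower order.

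Now use $\|G\|_k\le a\eps^{-1}\|G\|_k^2+\eps/a$ and sum over the cells. For any $a>0$ and all small $T$,
\begin{equation}\label{El}
\frac{d}{dt}E_l+c\big[\eps^{-1}(|G|_l^2-|G|_{l-1}^2)\big]\le C\big[\eps^{-1}|G|_{l-1}^2\big]+a\big[\eps^{-1}|G|_k^2\big]+C_a[\eps]+\mathcal R_l .
\end{equation}
Here $\mathcal R_l\lesssim[|W|_l^2]$ for $l<k$, and
\[
\mathcal R_k=\big[C_0\ell^{2k}|\nabla^kW|^2-2\cQ_k[W]\big],
\]
with $\cQ_k$ the form \eqref{Qform}.

\smallskip\noindent\textbf{4. Conclusion.}
The function $W$ is radial. Take $k$ with $\kappa k\ge C_0$, where $\kappa$ is given by Lemma \ref{scale}. That lemma and \eqref{cell} give $\mathcal R_l\lesssim[|W|_{k-1}^2]\lesssim[\eps]$ for every $l\le k$. Multiply \eqref{El} by $\Lambda^{k-l}$ and sum, with $\Lambda$ large and then $a$ small. We obtain
\[
\frac d{dt}\sum_l\Lambda^{k-l}E_l+c\big[\eps^{-1}|G|_k^2\big]\lesssim[\eps].
\]
Now $\int[\eps]\,dt=\iint\ell^{\delta/10-4}dx\,dt\lesssim T^{\delta/10}$, and $E(-T)\lesssim T^{7\delta/10}$ by \eqref{data2}. The energy does not increase at the restart $t=0$, by Fatou's lemma. This proves \eqref{imp1}.
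\end{proof}

From \eqref{source} and \eqref{imp1} we obtain, for every scale $\sr\lesssim T$,
\begin{equation}\label{source2}
\iint_{\ell\sim\sr,\ t\le t_*}|\ell\cS|_{k-1}^2\,\ell^{-4}\,dx\,dt\lesssim\sr^{19\delta/10}.
\end{equation}

\begin{proof}[Proof of \eqref{imp2}]
For $\sr=2^{-i}T$, $i\ge0$, let $D_\sr$ be the part of the domain in which
\[
t\ge-\sr,\qquad \sr+c_*(t+\sr)\le r\le R\sr-2(t+\sr).
\]
On $D_\sr$ we have $\ell\sim\sr$. Its base lies in the core, and its lateral boundaries are outflow boundaries for $\cP$. The $H^{k-1}$ energy estimate for $\cP W=\cS$, rescaled by $\sr$, and \eqref{source2} show that
\[
\int|W|_{k-1}^2\,\ell^{-3}dx\lesssim\sr^{8\delta/5}
\]
on every slice of $D_\sr$.

A point outside the core satisfies $-r/R\le t\le r$. By the choice of $R$, it lies in $D_\sr$ for the largest admissible $\sr\le(1-c_*)r/2$. Summing over scales gives $\cW^2\lesssim\sum_\sr\sr^{\delta/10}\lesssim T^{\delta/10}$.
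\end{proof}

\subsection{Control of the unstable component}

\begin{proposition}\label{select}
For small $T$ there is $\zeta$ as in \eqref{data} such that, for every $s\in(0,T)$, the solution exists on $[-T,T]$ and satisfies \eqref{BA}.
\end{proposition}

\begin{proof}
Consider first $t<0$. Put $\cW^*(\tau)=\sup_{\tau'\le\tau}\cW(\tau')$, which is small initially. By Lemma \ref{local}, Lemma \ref{metric} and \eqref{imp1}, the solution exists and satisfies $E\le1$ as long as $\cW^*\le3$.

Fix a continuous $\chi:[0,\infty)\to[0,1]$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. In the core, define
\[
\cS_\zeta(\tau)=\chi(\cW^*(\tau))\,|t|\,\cS(\tau),
\]
extended by zero once $\cW^*$ has reached $2$. By \eqref{source2},
\begin{equation}\label{Sz}
\int_\tau^{\tau+1}\|\cS_\zeta\|_X\lesssim e^{-19\delta\tau/20}\qquad(\tau\ge\tau_0).
\end{equation}
The map $\zeta\mapsto\cS_\zeta\in L^1_{\rm loc}([\tau_0,\infty);X)$ is continuous. Indeed, on a compact time interval a given solution either keeps $\cW^*<3$ or passes through $\cW^*=5/2$. In both cases continuous dependence covers the times at which nearby sources are nonzero.

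Since $\varpi<19\delta/20$, Lemma \ref{spec} and \eqref{Sz} show that
\[
\Psi(\zeta)=-\int_{\tau_0}^\infty e^{(\tau_0-\tau)\cL}\,\Pi\cS_\zeta(\tau)\,d\tau
\]
is continuous and is $O(T^{19\delta/20})$. By \eqref{data2}, the map
\[
\zeta\mapsto(\Pi|_{X_0})^{-1}\big(\Psi(\zeta)-\Pi(W(\tau_0)-\zeta)\big)
\]
sends the ball in \eqref{data} into itself. Brouwer's theorem gives a point $\zeta$ with $\Pi W(\tau_0)=\Psi(\zeta)$.

For this $\zeta$, let $W^\circ$ solve $\p_\tau W^\circ=\cL W^\circ+\cS_\zeta$ with datum $W(\tau_0)$. Then
\[
\Pi W^\circ(\tau)=-\int_\tau^\infty e^{(\tau-\tau')\cL}\,\Pi\cS_\zeta(\tau')\,d\tau' .
\]
We combine this with Duhamel's formula for $(1-\Pi)W^\circ$. Lemma \ref{spec} and \eqref{Sz} give $\|W^\circ(\tau)\|_X\lesssim e^{-4\delta\tau/5}$. As long as $\cW^*\le1$ we have $W=W^\circ$ in the core, and then \eqref{imp2} gives $\cW^*\le1/2$. Thus \eqref{BA} holds on $[-T,0)$.

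On compact subsets of $\{r>0\}$, the norms of $f$ stay bounded as $t\to0^-$. By Lemma \ref{local}, $f$ has a smooth limit there. We restart at $t=0$. The hypothesis of \eqref{imp2} is now known, so Proposition \ref{boot} improves both bounds in \eqref{BA}. By continuity the solution exists up to $t=T$.
\end{proof}

We denote this solution by $f^s$.

\subsection{Global Existence in the Exterior Strip}

Let $\chi_1$ be smooth, with $0\le\chi_1\le1$, $\chi_1=1$ on $(-\infty,2]$ and $\chi_1=0$ on $[3,\infty)$. At $t=T$ we replace $f^s$ by $\chi_1((r-T)/h)f^s$ and keep the value of $m(T,T+s)$.

\begin{proposition}\label{strip}
For small $h$ and every $s\in(0,h)$, the solution with these data exists on $\{t\ge T,\ r\ge t+s\}$. It vanishes outside the outgoing cone from $(T,T+3h)$, and this cone stays in $\{r\le t+Ch\}$. Inside the cone,
\begin{equation}\label{stripb}
\frac mr\lesssim T^{2-4\beta}+h^{1/2},\qquad |\p_r\mu|+|\p_r\lambda|+|\p_t\lambda|\le\fa_*(t),\qquad\int_T^\infty\fa_*\,dt\le C,
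\end{equation}
where $\fa_*$ does not depend on $s$. The norm $\|f\|_{6,6}$ of Section \ref{sec:local} is bounded on bounded time intervals, uniformly in $s$.
\end{proposition}

\begin{proof}
Use $(t-T)/h$ and $x/h$ as new variables, again called $t$ and $x$. Then $Q$ is replaced by $hQ$, and the moments in $\cF$, \eqref{field} and \eqref{bc} acquire a factor $h^2$. The inner boundary is $r=r_1+t$, where $r_1=(T+s)/h$. Put $d=r-r_1-t\ge0$ and
\[
\mathcal Y=\sum_{|I|+|J|\le6}(1+t)^{-2|J|}\iint e^{2j_*d}\,(p^0)^6\big((p^0)^2+t\big)^{j_*}|\p_IZ^Jf|^2\,\frac{dp\,dx}{r_1^2}.
\]
By Lemma \ref{metric}, $\mathcal Y(0)$ is bounded independently of $h$ and $s$.

\smallskip\noindent\textbf{1. Bootstrap.}
Assume that $\mathcal Y\le K(1+t)^b$, and that $d\le d_*$ on the cone from the outer edge of the data. The constants $b,d_*,K$ are fixed below, before $h$. Since $j_*\ge b+20$,
\begin{equation}\label{decay}
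\sum_{|I|+|J|\le6}\iint(p^0)^6|\p_IZ^Jf|^2\,dp\,dr\le C_K(1+t)^{-8}.
\end{equation}
The $p$-norms of the full derivative tensors are radial functions of $x$. The one-dimensional Sobolev inequality therefore gives the same bound pointwise in $x$, for derivatives of order at most five.

We have $h^2r\lesssim h(1+t)$. Equations \eqref{field} and \eqref{bc} then give, for small $h$,
\[
m\le m(0,r_1)+h^{1/2}r_1\le r_1/50 .
\]
Put
\[
\fa(t)=\frac{r_1}{(r_1+t)^2}+\frac{h^{1/2}}{(1+t)^{2}},\qquad\int_0^\infty\fa\,dt\le2 .
\]
For $d\le d_*$, the quantities $|\p_r\mu|$, $|\p_r\lambda|$, $|\p_t\lambda|$ and $|\cF|$ are at most $C\fa$, with $C$ absolute. Since $\fc=1$ at $d=0$, we get $|\fc-1|\le C\fa\,d$. Along the outer cone $\dot d=\fc-1$, so $d\le3e^{2C}$ there. We fix $d_*=4e^{2C}$.

Differentiating \eqref{field}, we find that the $x$-derivatives of $\fc$ and $e^\mu$ of orders $1$ to $6$ are $O(\fa)$. Those of $\cF$ are $O(\fa/(1+t))$. These bounds hold in $L^\infty$ up to order five and in $L^2(dr)$ at order six. Their constants do not depend on $K$ once $h$ is small.

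\smallskip\noindent\textbf{2. The energy estimate.}
Because the particles are massive, $1-|\hat p|\ge\frac12(p^0)^{-2}$. Hence $\cT$, applied to the logarithm of the weight in $\mathcal Y$, is at most
\[
2j_*\big(|\hat p|-1\big)+\frac{j_*}{(p^0)^2+t}+C\fa\le C\fa .
\]

The commutator $[\cT,\p_IZ^J]f$ contains three kinds of terms.
\begin{itemize}
\item Terms in which $\fc$ is undifferentiated and a boost has been exchanged for $\p_x$. They gain a factor $(1+t)^{-1}$ and contribute $b\mathcal Y/(1+t)$. This defines the absolute constant $b$.
\item Terms with an $x$-derivative of $\cF$. They contain at most one additional boost, and contribute $C\fa\mathcal Y$.
\item Terms with a derivative of $\fc$, or with $\cF$ itself. They contain no additional boost, and also contribute $C\fa\mathcal Y$.
\end{itemize}

The momentum weight is comparable to $\ang p^n+(1+t)^{j_*}\ang p^6$. By \eqref{tame}, \eqref{Zrule} and \eqref{decay}, the collision term contributes $C_Kh(1+t)^{-4}\mathcal Y\le\fa\mathcal Y$. Altogether,
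\[
\dot{\mathcal Y}\le\Big(\frac b{1+t}+C_1\fa\Big)\mathcal Y ,
\]
with $C_1$ independent of $K$. Taking $K>2e^{2C_1}\mathcal Y(0)$ closes the bootstrap. Lemma \ref{local}, applied with $r_+$ arbitrarily large, gives global existence. Undoing the scaling gives \eqref{stripb}.
\end{proof}

\section{Proof of the Naked Singularity}

\subsection{Proof of Theorem \ref{main}}

\begin{proof}
\textbf{1. The limit $s\to0$.}
By Lemma \ref{metric}, \eqref{bc} and \eqref{stripb}, we have $|\fc-1|\le\fa_0(t)(r-t-s)$ near the inner boundary. Here $\fa_0=Ct^{1-4\beta}$ on $(0,T)$ and $\fa_0=C\fa_*$ afterwards, so $\fa_0$ is integrable. Consequently $r-t-s$ changes only by a bounded factor along an outgoing light ray in this region.

It follows that every compact subset of $\{t\ge0,\ r>t\}$ lies outside an outgoing cone that starts at $t=0$ from a radius independent of $s$. The last estimate in Lemma \ref{local} bounds all derivatives $\p_IZ^Jf^s$ there, with all polynomial weights, uniformly in $s$. The equation bounds their time derivatives.

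A subsequence therefore converges locally, on each side of $t=T$. The functions $\mu^s$ converge as well, by \eqref{bc} and dominated convergence. The limit solves \eqref{kin}--\eqref{field} and obeys Lemma \ref{metric} and \eqref{stripb}. Along outgoing rays near $\{r=t\}$, the quantity $r-t$ changes by a bounded factor.

The limit is continuous across $\{t=0,\ r>0\}$ and across $\{t=T,\ r<T+2h\}$. It is also smooth, in the following sense. Near a point of radius $r_*>0$, use the time function $\int e^{\mu(t,r_*)}dt$, so that $\mu=0$ at $r=r_*$. The equations, including $\p_tm=-4\pi r^2\fc j$, then express all time derivatives through spatial ones. These charts are smoothly compatible with each other and with the central chart for $t<0$. They define the smooth structure, in which $t$ is a $C^1$ function.

\smallskip\noindent\textbf{2. The Cauchy hypersurface.}
The outgoing ray from the centre at time $-s_0$ reaches $t=T$ with $0<r-T\lesssim s_0$. Choose $s_0$ so that $r<T+h/2$ at that point. Tilting the ray slightly outwards and flattening it at both ends, we obtain a smooth spacelike graph $\Sigma=\{t=t_\Sigma(r)\}$. It satisfies $t_\Sigma=-s_0$ near $r=0$ and $t_\Sigma=T$ for $r\ge T+h$. Set
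\[
\cM=\{t\ge t_\Sigma(r),\ r>t\}.
\]
The modification of $f$ at $t=T$ took place only on $\Sigma$, so $(g,f)$ is a smooth solution on $\cM$.

A past-directed causal curve stays outside the outgoing cone through its starting point, and $t$ decreases along it. It therefore remains in a compact subset of $\cM$ until it meets $\Sigma$. Thus $\Sigma$ is a Cauchy hypersurface.

\smallskip\noindent\textbf{3. Properties (i)--(iv).}
On $\Sigma$ we have $f=0$ for $r\ge T+3h$, and the total mass is $O(T^{3-4\beta})$. Together with Lemma \ref{metric} and \eqref{stripb}, this gives (i) and (ii) when $T$ and $h$ are small.

At the centre $\mu=0$, and $M[\bar U]$ has temperature $|t|^{-\beta}$. Lemma \ref{metric} gives $\rho=(24\pi+o(1))|t|^{-4\beta}$. Since $\mathbf j=0$ there, \eqref{EB} gives $R_{ab}R^{ab}\ge64\pi^2\rho^2$. This proves (iii).

Along a radial null geodesic, the energy $\mathcal E$ measured in the frame satisfies
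\begin{equation}\label{red}
\frac{d}{dt}\ln\mathcal E=-\big(\p_t\lambda\pm\fc\,\p_r\mu\big),
\end{equation}
and the affine parameter is $\int e^\mu\mathcal E^{-1}dt$. A ray from the centre stays in $\{t<r\le t+Ch\}$ for all $t\ge T$. The right side of \eqref{red} is $O(|t|^{1-4\beta})$ for $t\le T$ and $O(\fa_*)$ afterwards. So $\mathcal E$ changes by a bounded factor, and (iv) follows.
\end{proof}

\subsection{Proof of Corollary \ref{cor}}

\begin{proof}
Let $\mathcal H$ be the outgoing cone from $(T,T+3h)$. It bounds the vacuum region and lies in $\{r\le t+Ch\}$. An ingoing geodesic normalized as in the statement has initial energy $e^{-\lambda}/2$. It reaches $\{r=t\}$ after a coordinate time at most $Ch$. By \eqref{red} and \eqref{stripb}, its affine length is at most $C'h$.

Suppose that it has an endpoint $P$ in an extension for which $\Sigma$ is Cauchy. On its way to $P$ it crosses the outgoing ray from every point of the centre. The whole centre then lies in the compact set $J^-(P)\cap J^+(\Sigma)$. This is impossible, because the continuous function $R_{ab}R^{ab}$ is unbounded on the centre.
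\end{proof}

\section{Appendix}

\subsection{Basic Lemmas on the Collision Operator}\label{sec:coll}

In this subsection the rest mass is $\sm\in[0,1]$. Thus $p^0=\sqrt{\sm^2+|p|^2}$ and $\sg^2=\sss-4\sm^2$. We let $M=M[U]$ with $U\in\mathcal K$, and
\[
w_n=\ang p^{-n}\ \ (n\ge6),\qquad N=M+\eta w_n\ \ (0\le\eta\le1),\qquad |f|_N^2=\int\frac{f^2}{N}dp,\qquad \mathfrak Mf=\int(1,p^0,p)f\,dp .
\]
All constants are uniform in $\sm$, $U$ and $\eta$. Fix $a>0$ with $M\le Ce^{-2ap^0}$.

Let $Q^+$ be the gain part of $Q$, which is symmetric in its arguments. Write $L=-\nu+K$, where $\nu=4\pi\sigma\int\vo M(q)\,dq$. We have
\[
\vo^2=(1-\hat p\cdot\hat q)^2-(1-|\hat p|^2)(1-|\hat q|^2)\le4 .
\]
Moreover $\vo^2\ge1/2$ if $p\cdot q\le0$ and $|q|\ge1$. Hence $c\le\nu\le C$.

Let $P=(p^0+q^0,p+q)$, and let $\omega_0$ be the direction of $p$ in the centre-of-momentum frame. Computing in that frame gives
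\begin{equation}\label{dis}
\frac{dp\,dq}{p^0q^0}=\frac{\sg}{2\sqrt\sss}\,dP\,d\omega_0,\qquad \vo\,dp\,dq=\frac{\sg^2}4\,dP\,d\omega_0 .
\end{equation}
So the measure $\vo\,dp\,dq\,d\omega$ is invariant under $(p,q)\leftrightarrow(p',q')$. For fixed $p,q$, the energy $p'^0$ is uniformly distributed on a subinterval of $[0,P^0]$ of length $\sg|p+q|/\sqrt\sss$. Since $\sss\le4p^0q^0$, every $\varphi\ge0$ satisfies
\begin{equation}\label{unif}
\vo\int\varphi(p'^0)\,d\omega\le\frac{8\pi}{|p+q|}\int_0^{P^0}\varphi .
\end{equation}

\begin{lemma}\label{bounds}
The following hold:
\begin{align}
&|Q(f_1,f_2)|_N\le C|f_1|_N|f_2|_N,\label{bil}\\
&|Q(f_1,f_2)|_{w_n}\le C\big(|f_1|_{w_n}|f_2|_{w_6}+|f_1|_{w_6}|f_2|_{w_n}\big),\label{tame}\\
&Z_iQ(f_1,f_2)=Q(Z_if_1,f_2)+Q(f_1,Z_if_2)-\hat p_iQ(f_1,f_2),\label{Zrule}\\
&\Big|\ang{f,M\Phi}_N-\int f\Phi\,dp\Big|\le C\sqrt\eta\,|f|_N .\label{orth}
\end{align}
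Let $1_\Lambda$ be the indicator function of $\{p^0\le\Lambda\}$. Then, with $C_1$ independent of $n$,
\begin{equation}\label{tail}
|Kf-1_\Lambda K1_\Lambda f|_N\le\big(C_1n^{-1/2}+o(1)\big)|f|_N\qquad(\Lambda\to\infty).
\end{equation}
\end{lemma}

\begin{proof}
Identity \eqref{Zrule} is the infinitesimal form of the Lorentz invariance of $p^0Q$. Estimate \eqref{orth} follows from the Cauchy--Schwarz inequality and $(N-M)^2/N\le\eta w_n$. In the other estimates the loss terms are controlled by $\|f\|_{L^1}\le C|f|_N$ and by the smallness of $\int_{p^0>\Lambda}N$. We treat the gain terms.

For positive weights $N_1,N_2$,
\[
|Q^+(f_1,f_2)|^2\le Q^+(N_1,N_2)\,Q^+(f_1^2/N_1,f_2^2/N_2).
\]
Integrating and using \eqref{dis}, we find
\begin{equation}\label{CS}
Q^+(N_1,N_2)\le\theta N\quad\Longrightarrow\quad|Q^+(f_1,f_2)|_N^2\le8\pi\sigma\theta\,|f_1|_{N_1}^2|f_2|_{N_2}^2 .
\end{equation}
The same holds when the collisions are restricted to a subset.

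Let $H\ge0$ depend only on $p'^0$ and $q'^0$. Then $\iint\vo H\,d\omega\,dq$ is a radial function of $p$. We test it against functions of $p^0$, exchange $(p,q)\leftrightarrow(p',q')$, apply \eqref{unif}, and average $|p'+q'|^{-1}$ over angles. This gives
\begin{equation}\label{rad}
\iint\vo H\,d\omega\,dq\le\frac C{|p|^2}\iint_{p'^0+q'^0\ge p^0}\frac{H\,dp'dq'}{\max(|p'|,|q'|)} .
\end{equation}

Take $H=w_n(p')w_6(q')1_{p'^0\ge q'^0}$. For $|p|\ge4$ we have $|p'|\ge|p|/4$, so \eqref{rad} is at most $Cw_n(p)$. For $|p|\le4$ the same bound holds because $H\le Cw_n(q)$. By symmetry and \eqref{CS}, this proves \eqref{tame}. It also gives $Q^+(w_n,w_n)\le Cw_n$. Since $Q^+(M,M)=\nu M$ and $M\le Cw_n$, we obtain $Q^+(N,N)\le CN$, and hence \eqref{bil}.

In \eqref{tail} only collisions with $P^0>\Lambda$ occur. Denote their gain term by $Q^+_\Lambda$, and take $N_1=Me^{-ap^0}$, so that $|M|_{N_1}\le C$. By \eqref{unif},
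\begin{equation}\label{tailM}
Q^+_\Lambda(N_1,M)\le CM(p)\int_{P^0>\Lambda}\frac{M(q)}{|p+q|}\,dq\le\frac C\Lambda M(p).
\end{equation}
To bound $Q_\Lambda^+(N_1,w_n)$ for large $|p|$, use \eqref{rad} with $H=e^{-ap'^0}w_n(q')$. The part $p'^0>p^0/n$ is exponentially small in $|p|$. On the rest, $|q'|\ge(1-2/n)|p|$, which gives at most $Cn^{-1}w_n(p)$ with $C$ independent of $n$. For bounded $p$, the term $Q^+_\Lambda(N_1,w_n)$ tends to zero uniformly as $\Lambda\to\infty$. Thus $Q^+_\Lambda(N_1,N)\le(C/n+o(1))N$, and \eqref{CS} gives \eqref{tail}.
\end{proof}

We need a spectral gap that survives the massless limit. The $L^4$ bound in the proof below is the Cauchy--Schwarz argument of Foschi \cite{Foschi}.

\begin{lemma}\label{gap}
For small $\sm$, we have $\ang{Lf,f}_M\le-c|f|_M^2+C|\mathfrak Mf|^2$.
\end{lemma}

\begin{proof}
Write $f=Mh$, use a star for evaluation at $q$, and let $\bar h(P)$ be the mean of $h(p')$ over $\omega$. By \eqref{dis}, the form $D(h)=-\ang{Lf,f}_M$ satisfies
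\begin{equation}\label{Dir}
\begin{split}
D(h)&=2\pi\sigma\iint\vo MM_*(h+h_*-2\bar h)^2\\
&=\int\nu Mh^2+4\pi\sigma\iint\vo MM_*hh_*-8\pi\sigma\iint\vo MM_*\bar h^2 .
\end{split}
\end{equation}
If the lemma fails, there are $\sm_i\to0$, $U_i\to U$ and $h_i$ with
\[
\int M_ih_i^2=1,\qquad \mathfrak M(M_ih_i)=0,\qquad D_i(h_i)\to0 .
\]
We may assume that $\sqrt{M_i}h_i\rightharpoonup\sqrt Mh$ in $L^2$.

\smallskip\noindent\textbf{1. The limit vanishes.}
The vector fields $(\hat p-\hat q)\times(\nabla_p-\nabla_q)$ annihilate functions of $P$. Their coefficients converge smoothly where $p,q\neq0$. The first line of \eqref{Dir} therefore gives, in the sense of distributions,
\[
(\hat p-\hat q)\times\big(\nabla h(p)-\nabla h(q)\big)=0\qquad\text{where }\hat p=\frac p{|p|}\ne\hat q=\frac q{|q|}.
\]
Test this in $q$ against a function $\varphi$ of small support with $\int\varphi=0$ and $\int\hat q\varphi$ a coordinate vector. It follows that $\nabla h=v_0+B\hat p$ for a constant vector $v_0$ and a constant matrix $B$. The displayed identity then forces $B$ to be a multiple of the identity. So $h\in\operatorname{span}(1,|p|,p)$, and the moment condition gives $h=0$.

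\smallskip\noindent\textbf{2. Compactness.}
We show that the last two terms of \eqref{Dir} tend to zero. Since $\nu\ge c$, this contradicts $D_i(h_i)\to0$. The kernels $\vo\sqrt{M_iM_{i*}}$ converge in $L^2$, which settles the middle term.

The last term is the square of a seminorm of $h_i$. By \eqref{unif} and Schur's test, the part of $h_i$ in $\{p^0<\epsilon\}$ contributes $O(\epsilon)$. By \eqref{tailM} and \eqref{CS}, the region $P^0>\Lambda$ contributes $O(\Lambda^{-1/2})$. We may thus assume that $h_i=0$ for $p^0<\epsilon$, and restrict to $P^0\le\Lambda$.

Let $d\pi_i=dp/p^0$ be the invariant measure on the mass shell in $\R^4$. By \eqref{dis}, what remains is at most
\[
C_\Lambda\big\|(h_iM_i\,d\pi_i)*(M_i\,d\pi_i)\big\|_{L^2(\R^4)}^2=C_\Lambda'\int|u_i|^2|v_i|^2 ,
\]
where $u_i$ and $v_i$ are the Fourier transforms of the two measures.

Since $d\pi_i*d\pi_i\le2\pi$, the Cauchy--Schwarz inequality gives $\|u_i\|_{L^4}^2\lesssim\int(h_iM_i)^2d\pi_i\le C_\epsilon$. Weak convergence gives $u_i\to0$ pointwise. Hence $|u_i|^2\rightharpoonup0$ in $L^2$. On the other hand, $v_i^2$ is the Fourier transform of $2\pi(\sg/\sqrt\sss)M_iM_{i*}$, viewed as a function of $P$. This function converges in $L^2(\R^4)$ by dominated convergence. So $\int|u_i|^2|v_i|^2\to0$.
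\end{proof}

\begin{lemma}\label{coerc}
If $n$ is large and then $\sm,\eta$ are small, then $\ang{Lf,f}_N\le-c|f|_N^2+C|\mathfrak Mf|^2$.
\end{lemma}

\begin{proof}
Let $f_1=1_\Lambda f$ and $f_2=f-f_1$. Then
\[
\ang{Lf,f}_N=\ang{Lf_1,f_1}_N-\ang{\nu f_2,f_2}_N+\ang{(K-1_\Lambda K1_\Lambda)f,f}_N .
\]
The first term differs from $\ang{Lf_1,f_1}_M$ by at most $C_\Lambda\eta|f|_N^2$. Also $|f_1|_M\ge|f_1|_N$, and $|\mathfrak Mf_2|\le o(1)|f|_N$ as $\Lambda\to\infty$. Apply Lemma \ref{gap} and \eqref{tail}, choosing first $n$, then $\Lambda$, then $\eta$.
\end{proof}

\subsection{A Smooth Self-Similar Euler Profile}

Let $c_s=1/\sqrt3$. For radial flows, with $v=\tanh\psi$, equations \eqref{euler} read $(\p_t+c_0\p_r)\varsigma=0$ and
\begin{equation}\label{riem}
(\p_t+c_\pm\p_r)(\psi\pm\sqrt3\,\theta)=\mp\frac{2c_sv}{r(1\pm c_sv)},\qquad c_0=v,\quad c_\pm=\frac{v\pm c_s}{1\pm c_sv}.
\end{equation}

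\begin{proposition}\label{profile}
For some $\beta\in(0.337,0.347)$, system \eqref{euler} has a radial solution $\bar U=(0,\bar\theta,\bar\psi e)$ that is smooth on $\mathcal C$ up to its boundary. The functions $\bar\psi$ and $e^{\bar\theta}$ are homogeneous of degrees $0$ and $-\beta$, and $e^{\bar\theta(t,0)}=|t|^{-\beta}$.

For $t<0$ let $z=r/|t|$ and $u=(z+v)/(1+zv)$. There is $z_s\in(0,1)$ such that
\begin{equation}\label{mono}
v'(0)=-\beta,\qquad v'<0<u'\ \text{ on }[0,z_s],\qquad u(z_s)=c_s,\qquad u>c_s\ \text{ on }(z_s,1).
\end{equation}
\end{proposition}

We use the Briot--Bouquet theorem \cite{Hille}. If $F$ is analytic, $F(0,y_0)=0$, and $\p_yF(0,y_0)$ is not a positive integer, then $xy'=F(x,y)$ has a unique analytic solution with $y(0)=y_0$. This solution depends continuously on parameters. The letters introduced in the proof are local to it.

\begin{proof}
\textbf{Step 1: the ODE.}
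With $\theta=-\beta\ln|t|+\vartheta(z)$, equations \eqref{riem} become
\begin{equation}\label{rz}
\big(z+v\pm c_s(1+zv)\big)(\psi\pm\sqrt3\vartheta)'=-\beta v\mp\big(\sqrt3\beta+2c_sv/z\big).
\end{equation}
Eliminating $\vartheta$ gives the equation of \cite{SWZ},
\begin{equation}\label{psiz}
\psi'=\frac{3\beta(1-v^2)+2v(1+zv)/z}{3(z+v)^2-(1+zv)^2}.
\end{equation}
Given $\psi$, the equation in \eqref{rz} with the upper sign defines $\vartheta$, and the other equation follows. If $\psi$ is odd in $z$, then $\vartheta$ is even.

For $0<z<1$ put $z=\tanh\chi$ and $\alpha=\chi+\psi$, so that $u=\tanh\alpha$. With $X=\coth\chi$ and $A=3(1-\beta)$, equation \eqref{psiz} becomes
\begin{equation}\label{ode}
(2-\cosh2\alpha)\,\alpha'=A-X\sinh2\alpha .
\end{equation}
The sonic point $(\chi_s,\alpha_s)$ is given by $\cosh2\alpha_s=2$ and $\coth\chi_s=A/\sqrt3$. Let $a_-<a_+$ be the roots of $6a^2-4Aa+A^2-3$, and put $\varrho=a_+/a_--1$. We take
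\[
A\in\mathcal I=\big[33/\sqrt{283},\ 15/\sqrt{57}\big]\subset(1.96,2).
\]
On $\mathcal I$ we have $0<a_-<1<a_+$, the number $\varrho$ decreases from $9$ to $8$, and $\beta\in(0.337,0.347)$. Also $\chi_s>2\alpha_s$ and $\alpha_s>0.658$.

We shall also use the unknown $q=-2\ln\cosh\alpha$, the variable $\xi=e^{-2\chi}$, and the functions
\[
P(q)=\frac{e^q}{2(1-e^q)},\qquad Y(q)=\frac{Ae^q}{2\sqrt{1-e^q}}=\frac A{\sinh2\alpha}.
\]
They satisfy $P'=P(1+2P)$ and $Y'=(1+P)Y$. Equation \eqref{ode} is equivalent to
\begin{equation}\label{odeq}
Y(q)+(1-P(q))\,\xi\p_\xi q=X=1+2\sum_{i\ge1}\xi^i .
\end{equation}

\smallskip\noindent\textbf{Step 2: two trajectories.}
Differentiating \eqref{ode} shows that
\begin{equation}\label{sec}
(2-\cosh2\alpha)\alpha''=
\begin{cases}(X^2-1)\sinh2\alpha&\text{where }\alpha'=0,\\ (X^2-1)\sinh(2\alpha-2\chi)&\text{where }\alpha'=1.\end{cases}
\end{equation}

The Briot--Bouquet theorem, applied to $v/z$ as a function of $z^2$, gives an odd analytic solution of \eqref{psiz} with $v'(0)=-\beta$. We call it the \emph{inner} trajectory. By \eqref{sec}, it satisfies $0<\alpha'<1$ as long as $\alpha<\alpha_s$. It reaches $\alpha_s$, since otherwise $\alpha'\ge c>0$ for large $\chi$. As $\alpha'$ is bounded, \eqref{ode} shows that this happens at $\chi=\chi_s$.

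Define $\alpha_\infty\in(\alpha_s,\chi_s)$ by $\sinh2\alpha_\infty=A$, and let $q_\infty$ be the corresponding value of $q$. Then
\[
Y(q_\infty)=1,\qquad P_0:=P(q_\infty)=\frac1{\sqrt{1+A^2}-1}\in(4/5,1).
\]
So \eqref{odeq} has a solution $q^\sharp$, analytic at $\xi=0$, with $q^\sharp=q_\infty+\xi+O(\xi^2)$. We call it the \emph{separatrix}, and write $\alpha^\sharp$ for the corresponding $\alpha$.

Follow the separatrix towards decreasing $\chi$. By \eqref{sec}, $0<\alpha'<1$ as long as $\alpha>\alpha_s$ and $\chi\ge\chi_s$. It therefore cannot reach $\alpha_s$ at any $\chi>\chi_s$. Nor can $\alpha^\sharp(\chi_s)$ exceed $\alpha_s$, for then \eqref{ode} would give $\alpha'=X\coth(\alpha+\alpha_s)>1$ at $\chi_s$. So the separatrix also ends at the sonic point.

\smallskip\noindent\textbf{Step 3: expansions at the sonic point.}
Put $x=\chi_s-\chi$ and $q=q_s+2c_sx\omega$, where $e^{q_s}=2/3$. Equation \eqref{odeq} reads $Y-X=\frac12(P-1)\p_xq$, or
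\[
x\p_x\omega=F(x,\omega),\qquad F(0,\omega)=\frac{(\omega-a_-)(a_+-\omega)}{\omega}.
\]
The function $F$ is analytic for small $x$ and $\omega$ in compact subsets of $(0,\infty)$.

On both trajectories $0<\alpha'<1$. The upper bound gives $\omega\le1+O(x)$. The lower bound gives $(Y-X)/x>0$, that is, $\omega\ge(A^2-3)/(4A)+O(x)$. Thus $(a_+-\omega)/\omega\ge c>0$. Integrating towards $x=0$, we find first that $\omega-a_-=O(|x|^{c'})$ for some $c'>0$. Since $\p_\omega F(0,a_-)=\varrho>1$, a second integration gives $\omega-a_-=O(x)$. These bounds are uniform for $A\in\mathcal I$.

The coefficients of a formal solution $\sum\omega_ix^i$ satisfy $\omega_0=a_-$ and $(\varrho-i)\omega_i=b_i$. Here $b_i$ depends continuously on $A$ and on the earlier coefficients. Let $d_i=\omega-\sum_{l<i}\omega_lx^l$. Then
\[
x\p_xd_i=(\varrho+O(x))d_i-b_ix^i+O(x^{i+1}).
\]
Hence, with an integrating factor $\mathcal J=|x|^\varrho(1+O(x))$,
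\begin{equation}\label{intf}
\p_x(d_i/\mathcal J)=-x^{i-1}|x|^{-\varrho}\big(b_i+O(x)\big).
\end{equation}
The constants are uniform as long as $\omega_0,\dots,\omega_{i-1}$ stay bounded. We draw two conclusions.
\begin{enumerate}
\item[(a)] If $8<\varrho<9$, then $d_9=K|x|^\varrho+O(x^9)$ for a constant $K$. The difference of two such solutions is a constant times $|x|^\varrho(1+O(x))$. So $K=0$ precisely for the analytic solution.
\item[(b)] If $\varrho=i\in\{8,9\}$, then $d_i=-b_ix^i\ln|x|+O(x^i)$. If moreover $b_i=0$, then $d_i=\omega_ix^i+O(x^{i+1})$ for some $\omega_i$. Repeated use of \eqref{intf} then shows that $\omega$ is asymptotic to a formal solution to all orders.
\end{enumerate}

\smallskip\noindent\textbf{Step 4: the separatrix is absolutely monotone.}
Let $P_l,Y_l>0$ be the Taylor coefficients of $P,Y$ at $q_\infty$. Write $\tilde q=q^\sharp-q_\infty=\sum_{i\ge1}\gamma_i\xi^i$, and let $[\cdot]_i$ denote the $i$-th coefficient of a series. By \eqref{odeq},
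\begin{equation}\label{rec}
\big(Y_1+(1-P_0)i\big)\gamma_i=2+\sum_{l=2}^i\Big(\frac ilP_{l-1}-Y_l\Big)[\tilde q^{\,l}]_i .
\end{equation}
Direct computation gives $Y_1=P_0+1$, $\gamma_1=1$, and
\begin{gather*}
Y_2-P_1=\tfrac12(1+P_0-P_0^2)\le1,\qquad \tfrac32P_1-Y_2=\tfrac12(3P_0^2-1)>0,\\
6(P_2-Y_3)=9P_0^3-4P_0-1>0 .
\end{gather*}

We claim that $Y_l\le P_{l-1}$ for all $l\ge3$. From $lP_l=P_{l-1}+2[P^2]_{l-1}$ and $2P_0\ge3/2$, induction gives $P_l\ge\frac32P_{l-1}$. Let $l\ge4$, and assume the claim for smaller indices. Then
\[
lY_l=Y_{l-1}+\sum_{i=0}^{l-1}Y_iP_{l-1-i}\le\frac{l+1}2P_{l-1}+\frac32P_{l-2}+P_{l-3}\le\Big(\frac{l+1}2+\frac{13}9\Big)P_{l-1}\le lP_{l-1}.
\]
This proves the claim, and \eqref{rec} gives $\gamma_i>0$ for all $i$.

By Pringsheim's theorem, a power series with positive coefficients is singular at its radius of convergence on the positive axis. So this series converges for $\xi<e^{-2\chi_s}$. Consequently, all $x$-derivatives of $q^\sharp$ of positive order are positive on $x<0$. In particular, for $h>0$ and $i\ge1$,
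\begin{equation}\label{diff}
\Delta_h^iq^\sharp:=\sum_{l=0}^i(-1)^l\binom il\,q^\sharp\big(-(l+1)h\big)\ge0 .
\end{equation}

Next we show that $q^\sharp$ is not asymptotic to a formal solution $q_s+\sum q_ix^i$ at $x=0$. Suppose it were. Then $q_1>0$, and $q_i\ge0$ by \eqref{diff}. Now let $P_l,Y_l$ denote the Taylor coefficients at $q_s$, and let $\tilde q=\sum_{i\ge1}q_ix^i$. Comparing coefficients of $x^i$ gives
\[
\sum_{l=1}^iY_l[\tilde q^{\,l}]_i-[X]_i=\frac{i+1}2\sum_{l=1}^i\frac{P_l}{l+1}[\tilde q^{\,l+1}]_{i+1}\ge\sum_{l=1}^i\frac{(i+1)q_1P_l}{2(l+1)}[\tilde q^{\,l}]_i .
\]
As power series in $e^q$, $P$ has constant coefficients, while those of $Y$ tend to zero. Hence $Y_l/P_l\to0$. For large $i$, each coefficient on the right is therefore at least $Y_l$. This contradicts $[X]_i>0$.

It follows from (b) that $b_i\ne0$ when $\varrho=i\in\{8,9\}$. In that case
\[
\Delta_h^{i+1}q^\sharp=-2c_sb_i\,(i+1)!\,h^{i+1}\ln h+O(h^{i+1}),
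\]
and \eqref{diff} gives
\begin{equation}\label{signs}
b_8>0\ \text{ at }\varrho=8,\qquad b_9>0\ \text{ at }\varrho=9 .
\end{equation}
For $8<\varrho<9$, the constant $K^\sharp$ of the separatrix is nonzero, by (a). The tenth derivative of $|x|^{\varrho+1}$ is positive on $x<0$. Hence $\Delta_h^{10}q^\sharp=-cK^\sharp h^{\varrho+1}+O(h^{10})$ with $c>0$, and so $K^\sharp<0$.

\smallskip\noindent\textbf{Step 5: shooting.}
Let $K(A)$ be the constant in (a) for the inner trajectory, where $x>0$. It is continuous in the interior of $\mathcal I$, because $x^{-\varrho}d_9\to K$ locally uniformly in $A$. Fix a small $x_0>0$.

Using \eqref{intf} with $i=9$, and \eqref{signs},
\[
K=O(1)+b_9\int_0^{x_0}x^{8-\varrho}dx\to+\infty\qquad(\varrho\uparrow9).
\]
Using \eqref{intf} with $i=8$, the function $d_8/\mathcal J-\omega_8x^{8-\varrho}$ has derivative $O(x^{8-\varrho})$. It tends to $K$ as $x\to0$. Hence
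\[
K=O(1)-\frac{b_8}{\varrho-8}\,x_0^{8-\varrho}\to-\infty\qquad(\varrho\downarrow8).
\]
Fix $A$ with $K(A)=0$. The inner trajectory then continues analytically through the sonic point, with slope $a_-\in(0,1)$. Since $K^\sharp<0$, it satisfies $q<q^\sharp$, that is $\alpha>\alpha^\sharp$, for $\chi>\chi_s$. This gives \eqref{mono}.

\smallskip\noindent\textbf{Step 6: the past light cone.}
For $\chi>\chi_s$ we have $X\sinh2\alpha>X\sinh2\alpha^\sharp>A$, so $\alpha$ increases. If $\alpha$ were bounded, it would tend to $\alpha_\infty$. The positive difference $\alpha-\alpha^\sharp$ would then tend to zero while solving a linear equation whose coefficient has a positive limit. This is impossible, so $\alpha\to\infty$. Then $\psi'=\alpha'-1=O(e^{-2\chi}+e^{-2\alpha})$ is integrable, and $\psi$ has a finite limit $\psi_1$ at $z=1$.

We have $\psi(\chi_s)<-\alpha_s$. As long as $\psi\le0$,
\[
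\alpha'-1=\frac{2-A+\sinh(2\alpha-\chi)/\sinh\chi}{\cosh2\alpha-2}\le\frac{1.04}{\cosh2\alpha-2},\qquad\text{so}\qquad\frac{d\psi}{d\alpha}\le\frac{0.52}{\sinh^2\alpha}.
\]
Integrating from $\alpha_s$, we see that $\psi$ stays negative and that
\begin{equation}\label{psi1}
\psi_1\le-0.658+0.52(\sqrt3-1)<-1/4 .
\end{equation}

\smallskip\noindent\textbf{Step 7: the future light cone.}
As functions of $t/r$, the unknowns $\psi$ and $\theta+\beta\ln r$ solve a system with leading coefficients $1-c_\pm t/r$. It is regular near $-1\le t/r\le1$ as long as $\psi$ is finite. It remains only to bound $\psi$.

Now put $-t/r=\tanh\chi$, $\chi\in\R$, and again $\alpha=\chi+\psi$. The equation becomes
\[
\alpha'=\frac{A+\tanh\chi\,\sinh2\alpha}{2+\cosh2\alpha},
\]
whose solutions are global. Ours satisfies $\psi\to\psi_1$ as $\chi\to+\infty$.

If $\chi\ge0$ and $\psi\ge-1/4$, then $e^{-2\alpha}\le2e^{-2\chi}\le2(1-\tanh\chi)$. Therefore
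\[
-\psi'=\frac{2-A+e^{-2\alpha}+(1-\tanh\chi)\sinh2\alpha}{2+\cosh2\alpha}\le1-\tanh\chi+0.16\,e^{-2\chi}.
\]
The right side has integral less than $0.78$ over $(0,\infty)$. If $\alpha(0)\ge\alpha_s$, we would get $\psi>-0.13$ for all $\chi\ge0$, contradicting \eqref{psi1}. So $\alpha(0)<\alpha_s$.

For $\chi\le0$ and $\alpha<\alpha_s$ we have $\alpha'>0$, and $\alpha'\ge c>0$ if also $\chi\le-1$. Hence $\alpha\to-\infty$ at least linearly as $\chi\to-\infty$. Then $\psi'=O(e^{2\chi}+e^{2\alpha})$ is integrable, and $\psi$ has a finite limit at $t=r$.
\end{proof}

\subsection{Spectral Analysis of the Linearized Operator}

For $l\ge1$, define
\begin{equation}\label{Qform}
\cQ_l[W]=\ell^{2l}\sum_{|I|=l}\Big\langle\sS\Big(\ell\,[\p_I,\cP]W-l\,(\p_t\ell+\sA^i\p_i\ell)\,\p_IW\Big),\ \p_IW\Big\rangle .
\end{equation}
Positivity of this form plays the role of the repulsivity conditions of \cite{MRRS,CGSS}. The use of a weight to produce it beyond the sonic point is in the spirit of \cite{CCSV}.

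\begin{lemma}\label{scale}
There are $\kappa>0$ and a smooth, positive, radial function $\ell$ on $\mathcal C$, homogeneous of degree one, such that for all $l\ge1$ and all radial $W$,
\[
\cQ_l[W]\ge\kappa l\,\ell^{2l}|\nabla^lW|^2-C_l|W|_{l-1}^2 .
\]
\end{lemma}

\begin{proof}
\textbf{1. Choice of $\ell$.}
We require that $\ell=-t$ near the axis and that
\begin{equation}\label{cond}
-(\p_t+c_a\p_r)\ell+\ell\,\p_rc_a>0\qquad\text{for }a\in\{-,0,+\}.
\end{equation}
On each ray from the origin, these are three affine inequalities for the angular derivative of $\ln\ell$. By a partition of unity, it is enough to solve them on each ray separately.

For $t<0$, write $\ell=|t|e^{-H(z)}$. Then \eqref{cond} reads $\Lambda_a'+H'\Lambda_a>0$, where $\Lambda_a=z+c_a$. For $z<1$,
\[
\Lambda_0=(1+zv)u,\qquad\Lambda_\pm=\frac{(1+zv)(u\pm c_s)}{1\pm c_sv}.
\]
Near $z=0$ we take $H'=0$, since $\Lambda_a'(0)\ge1-\beta$. For $0<z<z_s$ we have $\Lambda_-<0<\Lambda_0,\Lambda_+$. A suitable $H'$ then exists if
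\[
\frac{\Lambda_0}{|\Lambda_-|}=\frac{u(1-c_sv)}{c_s-u}\qquad\text{and}\qquad\frac{\Lambda_+}{|\Lambda_-|}=\frac{c_s+u}{c_s-u}\cdot\frac{1-c_sv}{1+c_sv}
\]
have positive derivatives. They do, by \eqref{mono}. At $z_s$ we have $\Lambda_-=0<\Lambda_-'$, and any large $H'$ works.

On all remaining rays, including those with $t\ge0$, we have $r-c_at>0$ for every $a$. All three characteristics thus cross the ray in the same direction. Condition \eqref{cond} holds if $\ell$ decreases fast enough in that direction.

\smallskip\noindent\textbf{2. Near the axis.}
Up to terms containing lower derivatives, $\cQ_l$ equals $l\ell^{2l}\sum_{|I|=l-1}\mathfrak q(\nabla\p_IW)$, where
\[
\mathfrak q(V)=-\sum_i\ang{\sS(\p_t\ell+\sA^j\p_j\ell)V_i,V_i}+\ell\sum_{i,j}\ang{\sS V_i,\p_i\sA^jV_j}.
\]
The $\sA^j$ are the coefficient matrices of \eqref{euler}, solved for $\p_tU$, and they depend only on $\bpsi$. Neglecting coefficients of size $|\bpsi|^2$, that system is
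\[
\p_t\varsigma+\bpsi\cdot\nabla\varsigma=0,\quad\p_t\theta+\tfrac23\bpsi\cdot\nabla\theta+\tfrac13\dv\bpsi=0,\quad\p_t\bpsi+\bpsi\cdot\nabla\bpsi-\tfrac13\bpsi\dv\bpsi+\nabla\theta=0 .
\]
On the axis, $\ell\nabla\bpsi=-\beta\,\mathrm{Id}$ and $\sS=\operatorname{diag}(s_1,s_2,s_3\mathrm{Id})$. Hence
\[
\mathfrak q(V)=\sum_i\ang{\sS V_i,V_i}-\beta\Big(s_1|V^\varsigma|^2+\tfrac23s_2|V^\theta|^2+s_3|V^{\bpsi}|^2-\tfrac13s_3(\operatorname{tr}V^{\bpsi})^2\Big)\ge(1-\beta)\sum_i\ang{\sS V_i,V_i}.
\]
By continuity, $\mathfrak q$ is positive definite in a conical neighbourhood of the axis.

\smallskip\noindent\textbf{3. Away from the axis.}
For radial $W$ we have $\nabla^lW=e^{\otimes l}\otimes\p_r^lW$, up to lower derivatives. The vector $\p_r^lW$ lies in the span of $(1,0,0)$ and $(0,\pm c_s,e)$. By \eqref{riem}, these are eigenvectors of $\sA^ie_i$ with the distinct eigenvalues $c_0,c_\pm$, so they are $\sS$-orthogonal. They do not depend on $r$. Thus $\mathfrak q$ is diagonal on them, and its entries are positive multiples of the left sides of \eqref{cond}. Young's inequality absorbs the lower derivatives.
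\end{proof}

\begin{lemma}\label{spec}
For large $k$, the operator $\cL$ generates a strongly continuous semigroup on $X$. There are $\varpi\in(4\delta/5,9\delta/10)$ and a finite-rank projection $\Pi$, commuting with the semigroup, such that
\[
\|e^{\tau\cL}(1-\Pi)\|\le Ce^{-\varpi\tau},\qquad\|e^{-\tau\cL}\Pi\|\le Ce^{\varpi\tau}\qquad(\tau\ge0).
\]
\end{lemma}

\begin{proof}
The system $\cP W=0$ is symmetric hyperbolic with smooth coefficients, and $\{r=R|t|\}$ is an outflow boundary. Extending the data, solving and restricting defines the semigroup.

Let $l=k-1$ and $\mathcal E=\sum_{|I|=l}\int_{r\le R|t|}\ell^{2l-3}\ang{\sS\p_IW,\p_IW}\,dx$. Integration by parts gives
\[
\frac{d\mathcal E}{dt}\le\int_{r\le R|t|}\big(C_0\ell^{2l}|\nabla^lW|^2-2\cQ_l[W]\big)\ell^{-4}dx .
\]
For large $l$, Lemma \ref{scale} and interpolation yield $d\mathcal E/d\tau\le-2\mathcal E+C\|W\|_{L^2(B_R)}^2$. Together with the $L^2$ energy estimate, this gives
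\[
\|e^{\tau\cL}W\|_X\le Ce^{-\tau}\|W\|_X+C_\tau\|W\|_{L^2(B_R)} .
\]
The embedding $X\subset L^2$ is compact, so the essential growth bound of the semigroup is at most $-1$.

We apply \cite[Corollary IV.2.11 and Theorem V.3.1]{EN}. In a closed half-plane to the right of the essential growth bound, the spectrum consists of finitely many eigenvalues of finite multiplicity. On the complement of their generalized eigenspaces, the semigroup has the corresponding decay. Choose $\varpi$ so that no eigenvalue has real part $-\varpi$, and let $\Pi$ be the Riesz projection for the eigenvalues to the right of that line.
\end{proof}

\subsection{Existence of Local-in-time Solutions and Uniqueness}\label{sec:local}

On a slice $\{r_-\le r\le r_+\}$, put
\[
\|f\|_{l,n}^2=\sum_{|I|+|J|\le l}\iint\ang p^n|\p_IZ^Jf|^2\,dp\,dx .
\]
We call $f$ \emph{smooth} if all these norms are finite. We call a moving boundary an \emph{outflow} boundary if it advances into the region with speed at least $\fc$.

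\begin{lemma}\label{local}
Let $r_-$ be as in \eqref{bc} and let $\dot r_+=-2$. Take a smooth, nonnegative, spherically symmetric datum with $2m/r<1/2$ and $\fc<3/2$.

Then \eqref{kin}--\eqref{bc} has a unique local solution. It is smooth and nonnegative, solves \eqref{EB}, vanishes outside the causal future of its initial support, and depends continuously on smooth families of data. It continues as long as $\|f\|_{6,6}$ is bounded, the two inequalities hold uniformly, and $r_+-r_-$ is bounded below.

On any nondegenerate radial subregion with outflow boundaries, $\|f\|_{l,n}$ is bounded in terms of its initial value and of bounds for $\|f\|_{6,6}$, $\lambda$ and $\mu$ on that subregion.
\end{lemma}

\begin{proof}
Let $l\ge5$. The moments $\rho,\mathbf j,\mathsf P$ are bounded in $H^l$ by $\|f\|_{l,6}$. By \eqref{field}, \eqref{bc} and \eqref{hardy}, the functions $\lambda$, $\mu$, $\fc$ and the coefficients of $\cF$ are locally Lipschitz functions of $f$ with values in $H^l$. No derivative is lost.

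The commutator of $\cT$ with $\p_IZ^J$ has order $|I|+|J|$, and $|Z\ang p^n|\le n\ang p^n$. Using \eqref{tame} and \eqref{Zrule}, the energy estimate for the transport equation gives
\[
\frac d{dt}\|f\|_{l,n}^2\le C\big(\|f\|_{\max(l-1,6),6}\big)\big(1+\|f\|_{l,n}^2\big)\qquad(l\ge6,\ n=6).
\]
For $n>6$ the same estimate holds with a constant depending on $\|f\|_{l,6}$. Outflow boundaries contribute terms of favourable sign.

We now iterate. At each step we compute the metric and the collision term from the previous iterate, and solve the linear transport equation. Every iterate has $\fc=1$ at $r_-$, so no boundary data are needed. For a short time the iterates are bounded in $\|\cdot\|_{6,6}$ and contract in $\|\cdot\|_{5,6}$. This gives existence, uniqueness and the continuation criterion. The displayed estimate propagates all higher norms, by induction on $l$, also on subregions. Interpolation gives continuous dependence in every norm. The $L^2$ estimate outside the causal future of the support gives the support property.

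The negative part of $f$ satisfies $\cT f_-\le Cf_-+2e^\mu Q^+(|f|,f_-)$. The proof of \eqref{tame} bounds $Q^+$, so Gr\"onwall's inequality gives $f_-=0$.

It remains to recover \eqref{EB}. We argue as in \cite{RR}. Multiply \eqref{kin} by $p^0$ and integrate in $p$. Using
\[
\p_r(\lambda+\mu)=4\pi re^{2\lambda}(\rho+e\cdot\mathsf Pe),
\]
we obtain $\p_t\rho+\dv(\fc\,\mathbf j)=0$. With \eqref{bc}, this gives $\p_tm=-4\pi r^2\fc j$, that is,
\[
\p_t\lambda=-4\pi re^{\lambda+\mu}j .
\]
Hence $\cF=(\p_t\lambda\ \hat p\cdot e+\fc\,\p_r\mu)\,e$, so $e^{-\mu}p^0\cT$ is the geodesic spray acting on symmetric functions. Thus $f$ solves the Boltzmann equation, and its energy--momentum tensor is divergence free. The $tt$, $rr$ and $tr$ components of the Einstein equations hold. The angular components follow from the contracted Bianchi identity.
\end{proof}

\end{document}
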